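# The Markov property for singular SPDEs in the full subcritical regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $\Phi^4_{4-\delta}$ equation defines a strong Markov process for arbitrarily small $\delta>0$. The same holds, up to a possible blow-up, for a class of subcritical equations with polynomial nonlinearity, additive Gaussian noise and a parity symmetry. This class includes the fractional $\Phi^4_3$ equation in its whole subcritical range. The state space is a nonlinear Polish space of distributions in which smooth functions are dense. The proof controls all the nonlinear expressions generated by the initial condition and the future noise, by combining a discrete renormalisation flow with the Gaussian Poincaré inequality.

## 1 Introduction

Our goal is to associate a Markov process to the equation
$$\partial_tu+(-\Delta)^{\sigma/2}u=F(u)+\xi,\qquad \xi=(1-\Delta)^{-\beta/2}\zeta,\tag{1.1}$$
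on the torus $\mathbf T^d$, arbitrarily close to criticality. Here $\sigma>0$, $\beta\ge0$, $\zeta$ is space-time white noise, and $F$ is a polynomial in $u$ and its spatial derivatives. Solutions have regularity just below $-\alpha_0$, where
$$\alpha_0=(d-\sigma)/2-\beta .$$
The main examples have $F(u)=-u^3$, which is subcritical when $2\alpha_0<\sigma$. The choice $(d,\sigma,\beta)=(4,2,\delta/2)$ gives the $\Phi^4_{4-\delta}$ equation. The choice $d=3$, $\beta=0$, $\sigma\in(3/2,2]$ gives the fractional $\Phi^4_3$ equation.

Near criticality, the general solution theories [BCCH21, Duc25] require a special initial condition: a regular perturbation of an explicit distribution built from the past of the noise. Restarting the equation at time $s$ then uses information which is not visibly contained in $u(s)$. Hölder–Besov spaces do not remove this difficulty. For $x\in\mathcal C^{-\alpha}$, the cube of the linear evolution of $x$ has size $t^{-3\alpha/\sigma}$, which is not integrable once $3\alpha\ge\sigma$; see [COW22, Che24] for the resulting ill-posedness.

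The Markov property close to criticality is stated as an open problem in [CM26], with $\Phi^4_{4-\delta}$ as the example. We solve it for all equations satisfying Assumption 1.1 below.

### 1.1 Outline of the paper

Section 2 introduces effective forces and their norms, and Section 3 renormalises the stationary effective force. In Section 4 we estimate the effect of an initial condition and construct the state space. Section 5 contains the pathwise solution theory, and Section 6 proves the Markov property. No result from the theory of singular SPDEs is assumed.

### 1.2 Related works and open problems

Our starting point is an idea of Chandra, Chevyrev, Hairer and Shen [CCHS24]; see also [CC23, CC24]. For the 3D Yang–Mills–Higgs equation, they measure an initial condition $X$ together with $e^{t\Delta}X\otimes\nabla e^{t\Delta}X$, and complete the smooth functions in the resulting nonlinear metric. The completion still consists of distributions, and the dynamic preserves it. In their setting one quadratic expression suffices, and the solution at a fixed time is a harmless perturbation of a Gaussian field.

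Chevyrev and Mirsajjadi extended this construction to the full subcritical regime for equations *without noise* and with random initial data. They used Feynman diagrams in [CM24] and a spectral gap inequality in [CM26].

Two further difficulties arise for (1.1). The initial condition interacts with the future noise and the counterterms to arbitrarily high order. Moreover, the state space must contain the solution at positive times, whose singular part is far from Gaussian.

We therefore replace the quadratic expression of [CCHS24] by the whole effective force. Effective forces come from the renormalisation group approaches of Kupiainen [Kup16] and Duch [Duc25]. From [Duc25] we also take the order of induction and the comparison with the stationary force away from the initial time. The use of the Poincaré inequality in place of diagrams or cumulants follows [LOTT24, HS24]. The splitting into a rough part and a bounded remainder goes back to [DD03, BCCH21].

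We do not treat multiplicative noise or equations without the parity symmetry. Our class includes focusing equations, and we do not address non-explosion. A priori bounds for the defocusing cubic equation were obtained, in other frameworks, in [CMW23, DGR23, EW24].

### 1.3 Notation and conventions

Functions on $\mathbf T^d$ are viewed as periodic functions on $\mathbf R^d$. Fields take values in a fixed Euclidean space, but we use scalar notation. We write $\Lambda=(-\Delta)^{\sigma/2}$ and $P_t=e^{-t\Lambda}$, and we let $\mathcal C^{-\alpha}$ be the closure of $C^\infty(\mathbf T^d)$ in $B^{-\alpha}_{\infty,\infty}$.

A *monomial of type $(m,k)$* is a constant-coefficient product of $m\ge1$ factors $\partial^{k_l}u$, with $k$ spatial derivatives in total. Let $\mathcal N$ be the span of the monomials for which
$$(m-1)\alpha_0+k<\sigma\qquad\text{and}\qquad m+k\text{ is odd}.$$

**Assumption 1.1.** We have $\alpha_0>0$ and $0\ne F\in\mathcal N$.

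The first condition defining $\mathcal N$ is subcriticality. The second says that $F$ commutes with the map $\iota u=-u(-\,\cdot)$, where only space is reflected. It holds for odd polynomials in $u$ and for Yang–Mills type terms $u\,\partial u+u^3$.

Fix an even spatial mollifier $\chi\in C_c^\infty$ and set $\xi_\varepsilon=\chi^\varepsilon*\xi$. For $C_\varepsilon\in\mathcal N$ and smooth $x$, let $\Phi^\varepsilon(x)$ be the maximal solution to
$$\partial_tu+\Lambda u=F(u)+C_\varepsilon(u)+\xi_\varepsilon,\qquad u(0)=x .\tag{1.2}$$
It is smooth in space. Since each monomial has fewer than $\sigma$ derivatives, it can be continued as long as it stays bounded.

Let $\mathcal W$ be the set of continuous paths $u\colon[0,T^*)\to\mathcal C^{-\alpha}$, with $T^*\in(0,\infty]$, which are unbounded if $T^*<\infty$. Similarly to [CCHS22], put $\omega_M(t)=(M-\sup_{s\le t}|u(s)|_{\mathcal C^{-\alpha}})_+$ and $\Pi_Mu=(\omega_M,\omega_Mu)$, extended by zero after $T^*$. Then
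$$d_{\mathcal W}(u,\bar u)=\sum_{M\ge1}2^{-M}\Big(1\wedge\sup_{t\le M}|\Pi_Mu(t)-\Pi_M\bar u(t)|\Big)$$
is a complete separable metric. Convergence to $u$ means uniform convergence on compact subsets of $[0,T^*(u))$.

Let $\mathcal F_t$ be the completed $\sigma$-field generated by $\zeta$ on $[0,t]$, and let $\zeta'$ be an independent copy of $\zeta$. We write $\mathcal H$ for the Cameron–Martin space of $(\zeta,\zeta')$ and $D$ for the Malliavin derivative. We use the Gaussian Poincaré inequality [Pis86]:
$$\|X-\mathbf EX\|_{L^p}\le C_p\big\||DX|_{\mathcal H}\big\|_{L^p},\qquad 2\le p<\infty.\tag{1.3}$$
Finally, define $q_0<q$ by $d/q_0=d/2-\beta$ and $d/q=\alpha_0$.

**Definition 1.2.** A random distribution $Y=Y(\zeta')$ on $\mathbf T^d$ is *admissible* if it is Malliavin differentiable, its law is invariant under translations and under $\iota$, and
$$[Y]_{\kappa,p}:=\big\|\,\|DY\|_{\mathcal H\to B^{-\kappa}_{q,\infty}}\big\|_{L^p}<\infty\qquad\text{for all }\kappa>0,\ p<\infty .$$

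These two symmetries force a random field to be centred. We use this repeatedly.

### 1.4 Main theorems

Throughout, Assumption 1.1 holds and $\alpha>\alpha_0$ is sufficiently close to $\alpha_0$.

**Theorem 1.3 (State space).** There is a Polish space $\mathcal S$, continuously injected into $\mathcal C^{-\alpha}$, with the following properties.

1. Smooth functions form a dense subset of $\mathcal S$, and addition is a continuous map $\mathcal S\times C(\mathbf T^d)\to\mathcal S$.
2. Every admissible $Y$ belongs to $\mathcal S$ almost surely. This includes the Gaussian free field with covariance $(1-\Delta)^{-\beta-\sigma/2}$.

**Theorem 1.4 (Local existence).** There are counterterms $C_\varepsilon\in\mathcal N$ and a map $x\mapsto\Phi(x)$ from $\mathcal S$ to adapted $\mathcal W$-valued random variables such that:

1. $\Phi(x)$ starts at $x$ and is continuous in probability as a function of $x\in\mathcal S$;
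2. $\Phi^\varepsilon(x)\to\Phi(x)$ in probability for every smooth $x$.

Neither $\mathcal S$ nor $\Phi$ depends on $\chi$.

**Theorem 1.5 (Markov property).** Let $x\in\mathcal S$ and $u=\Phi(x)$. Almost surely, $u$ is a continuous $\mathcal S$-valued function on $(0,T^*)$. For every $s\ge0$,
$$u(s+\cdot)=\Phi\big(u(s);\zeta(s+\cdot)\big)\qquad\text{a.s. on }\{s<T^*\}.\tag{1.4}$$
Moreover, $u$ is a time-homogeneous strong Markov process on $\mathcal S$, killed at $T^*$.

**Remark 1.6.** Some symmetry is natural if smooth data are to be allowed. Take $F=u^2$ and $2\alpha_0\ge\sigma$. The variance of the linear solution started from $0$ differs from the stationary one by order $t^{-2\alpha_0/\sigma}$. No time-independent constant can then renormalise the second Picard iterate.

## 2 Effective forces

Let $\gamma_0>0$ be the minimum of $\sigma-(m-1)\alpha_0-k$ over the monomials of $F$, and let $\mathsf p$ be the largest $m$ occurring in $\mathcal N$. Fix $\alpha>\alpha_0$, $\gamma>0$, $\theta$ and an integer $N$ such that
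$$\gamma+\mathsf p(\alpha-\alpha_0)<\gamma_0,\qquad\alpha/\gamma\notin\mathbf N,\qquad\sigma-\gamma_0<\theta<\sigma,\qquad N\gamma\ge\sigma+\alpha .$$
Indices $(n,m)$ range over $(0,0)$ and the pairs with $1\le n\le N$ and $0\le m\le1+n(\mathsf p-1)$. We call $(n',m')$ *earlier* than $(n,m)$ if $n'<n$, or if $n'=n$ and $m'>m$. Set
$$\rho_0(n,m)=n\gamma_0+(m-1)\alpha_0-\sigma,\qquad\rho(n,m)=n\gamma+(m-1)\alpha-\sigma .$$
Our choices give $\rho<\rho_0$ for every index.

For $j\ge0$ put $\ell_j=2^{-j}$, $\partial_j=(\ell_j^\sigma\partial_t,\ell_j\nabla)$ and $|(t,\bar y)|_j=(|t|^{1/\sigma}+|\bar y|)/\ell_j$. Let $G$ be the fundamental solution of $\partial_t+\Lambda$ on $\mathbf R^{1+d}$. Take a smooth $\vartheta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
$$\vartheta_j(t)=\vartheta(t/\ell_j^\sigma),\qquad G_{\le j}=\vartheta_jG,\qquad G_{>j}=G-G_{\le j},\qquad G_j=G_{\le j}-G_{\le j-1}\quad(j\ge1).$$
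The kernel $G_j$ is supported in $\ell_j^\sigma\le t\le2\ell_{j-1}^\sigma$. At times of order one, all derivatives of $G$ decay at least like $|\bar y|^{-d-\sigma}$. By scaling,
$$\int(1+|y|_j)^\theta\,|\partial_j^kG_j(y)|\,dy\lesssim_k\ell_j^\sigma .\tag{2.1}$$

### 2.1 Norms on functionals

We consider random $m$-linear maps $U$ with values in distributions. Their arguments are smooth functions on $\mathbf R^{1+d}$ whose derivatives are bounded on bounded time intervals. For $m=0$, $U$ is just a random distribution.

A *representation of order $r$ at scale $j$* is an identity
$$U[\phi_1,\dots,\phi_m]=\int\partial_j^{k_0}\Big(a\prod_{l=1}^m(\partial_j^{k_l}\phi_l)(\cdot-y_l)\Big)\,d\nu .\tag{2.2}$$
Here $(a,k,y)$ depends measurably on a parameter, which is integrated against a deterministic measure $\nu$. The *coefficient* $a$ is a random field on $\mathbf R\times\mathbf T^d$, while $k$ and $y$ are deterministic. We require $|k_l|\le r$, and that the time component of each $y_l$ lies in $[0,r\ell_j^\sigma]$.

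We use three families of seminorms on coefficients. In each, $p\ge2$ is an integer and space-time norms are taken over $[-p,p]\times\mathbf T^d$:
$$\begin{aligned}\|a\|^\circ_{j,p}&=\big\|\sup|a|\big\|_{L^p},\\ \|a\|^\star_{j,p}&=\|a\|^\circ_{j,p}+\ell_j^{-\sigma-\alpha_0}\big\|\,\|Da\|_{\mathcal H\to L^2_tL^{q_0}}\big\|_{L^p},\\ \|a\|^\flat_{j,p}&=\|a\|^\circ_{j,p}+\ell_j^{-\alpha_0}\big\|\,\|Da\|_{\mathcal H\to L^\infty_tL^{q}}\big\|_{L^p}.\end{aligned}$$
For $\star$ we allow only *stationary* coefficients, meaning those covariant under space-time shifts of the noise. For each family, set
$$\|U\|_{j,p}=\inf\int\big(1+\max_l|y_l|_j\big)^\theta\,\|a\|_{j,p}\,d\nu,\qquad|\phi|_{j,p}=\max_{|k|\le r}\|\partial_j^k\phi\|_{j,p}.$$
The infimum is over representations of order $r$ for which the integral is finite for every $p$. These seminorms define complete spaces, since a rapidly convergent series can be summed by joining the representations of its terms.

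We usually omit $p$ and $r$. A bound between such seminorms is uniform in the scales and is understood as follows. Given the orders on the right, it holds for some order on the left. Given $p$ on the left, it holds with some $p'$ on the right. Our inductions have finitely many steps, so we attach once and for all a sufficiently large order to each index $(n,m)$, chosen after the earlier ones.

We write $\|U_j\|_j\lesssim\ell_j^{b-}$ if $\sup_j\ell_j^{\kappa-b}\|U_j\|_{j,p}<\infty$ for all $\kappa>0$ and all $p$. These suprema serve as seminorms on families $(U_j)$.

**Lemma 2.1.** For each of the three families, the seminorms at scales $j$ and $j-1$ are equivalent, and
$$\|U[\,\cdot\,,G_j*W[\cdot]]\|_j\lesssim\ell_j^\sigma\|U\|_j\|W\|_j,\qquad\|U[\phi_1,\dots,\phi_m]\|_j\lesssim\|U\|_j\prod_l|\phi_l|_j .$$
If $W$ is $0$-linear, then $|G_j*W|_j\lesssim\ell_j^\sigma\|W\|_j$. Multiplication by a smooth function of $t/\ell_j^\sigma$ with bounded derivatives is bounded for $\circ$ and $\flat$.

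*Proof.* In the composition, move onto $G_j$ both the outer derivative of $W$ and the derivative acting on the last argument of $U$. The new coefficients are products of translates of the old ones, and the shifts add up. The Leibniz rule and Hölder's inequality give $\|aa'\|_{j,p}\lesssim\|a\|_{j,2p}\|a'\|_{j,2p}$. The weight is submultiplicative up to a constant, so (2.1) yields the first bound. The other claims follow from (2.2) in the same way. ∎

### 2.2 Changing scale

The next lemma collects the gains available when a functional is viewed at a coarser scale. If $\|U\|_j^\star<\infty$, then $\mathbf EU$ is translation invariant. For an integer $0\le k\le\theta$, let $\mathrm{Loc}^kU$ be the $m$-linear spatial differential operator whose symbol is the degree $k$ Taylor term, at zero frequency, of the symbol of $\mathbf EU$. Put $\mathrm{Loc}=\sum_{k\le\theta}\mathrm{Loc}^k$.

**Lemma 2.2.** Let $i\le j$, $\mu=\ell_j/\ell_i$ and $\kappa>0$.

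(a) $\|U\|_j^\flat\lesssim\|U\|_j^\star$.

(b) $\|U-\mathbf EU\|_i^\star\lesssim\ell_i^{-\kappa}\mu^{\sigma+\alpha_0}\|U\|_j^\star$.

(c) The coefficients of $\mathrm{Loc}^kU$ are $O(\ell_j^k\|U\|^\star_j)$, and $\|\mathbf EU-\mathrm{Loc}\,U\|_i^\star\lesssim\mu^\theta\|U\|_j^\star$.

(d) Suppose the values of $U$ are supported in $0\le t\le C\ell_j^\sigma$. Then $\|U\|_i\lesssim\mu^\sigma\|U\|_j$ for $\circ$ and $\flat$. If also $\mathbf EU=0$, then $\|U\|_i^\flat\lesssim\ell_i^{-\kappa}\mu^{\sigma+\alpha_0}\|U\|_j^\flat$.

*Proof.* The Dirac mass on $\mathbf R^{1+d}$ is a finite sum $\sum_k\partial^k\eta_k$ with $\eta_k\in C_c^2$: take tensor products of cut-off versions of $t_+^3/6$ and of smooth functions. Let $\eta_{k,i}$ be the $L^1$-preserving rescaling of $\eta_k$ to scale $i$. In (2.2), substitute
$$a=\sum_k\partial_i^k(\eta_{k,i}*a),$$
and use the Leibniz rule to move $\partial_i^k$ outside or onto the $\phi_l$. Replacing $\partial_j$ by $\partial_i$ produces factors at most $1$, and $|y|_i\le|y|_j$. We obtain a representation at scale $i$ with coefficients $b=\eta_{k,i}*a$. For (a), (b) and (d), it remains to bound $b$.

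(a) Young's inequality shows that convolution with $\eta_{k,j}$ maps $L^2_tL^{q_0}$ to $L_t^\infty L^q$ with norm $O(\ell_j^{-\sigma})$.

(b) Replace $a$ by $a-\mathbf Ea$. Young's inequality bounds the Malliavin part of $\|b\|_i^\star$ by $\mu^{\sigma+\alpha_0}\|a\|_j^\star$. Since $\sigma/2+d/q_0=\sigma+\alpha_0$, Hölder's inequality and (1.3) give, at each point $z$,
$$\|b(z)\|_{L^p}+\|\partial_ib(z)\|_{L^p}\lesssim\mu^{\sigma+\alpha_0}\|a\|_j^\star .\tag{2.3}$$
Now apply the Sobolev embedding on each of the $O(\ell_i^{-d-\sigma})$ boxes of scale $i$. This bounds the supremum of $b$ at the cost of a factor $\ell_i^{-(d+\sigma)/p}$, and we take $p$ large.

(d) After multiplying $U$ by a cutoff, we may assume that $a$ is supported in $|t|\lesssim\ell_j^\sigma$. On such fields, convolution with $\eta_{k,i}$ has norm $O(\mu^\sigma)$ on $L^\infty$ and on $L_t^\infty L^q$. This proves the first bound, and it bounds the Malliavin part of $\|b\|^\flat_i$ by $\mu^{\sigma+\alpha_0}\|a\|_j^\flat$. From $L_t^\infty L^q$ to $L^\infty$ the norm is $O(\mu^\sigma\ell_i^{-\alpha_0})$. If $\mathbf EU=0$, we may centre $a$. Then (2.3) holds with $\flat$ in place of $\star$, and we conclude as in (b).

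(c) The coefficients of $\mathbf EU$ are constants, so the outer derivative can be moved onto the arguments. Consider one term $\prod_l(\partial_j^{k_l}\phi_l)(\cdot-y_l)$, and put $h=\mu(1+\max_l|y_l|_j)$. Expand it in $y$ and keep the terms with no time derivative and with $k\le\theta$ spatial derivatives in total. These make up $\mathrm{Loc}$. They have coefficients $O((\ell_ih)^k)$, which gives the first claim, and norm $O(h^k)$ at scale $i$.

If $h\ge1$, the original term and the kept terms each have norm $O(h^\theta)$ at scale $i$. If $h<1$, use Taylor's formula with integral remainder, first in time and then in space. Each remainder carries a time derivative or more than $\theta$ spatial derivatives, and so has norm $O(h^\theta)$, because $\theta<\sigma$. Integrating against $\nu$ completes the proof. ∎

### 2.3 The flow

Let $C_\varepsilon=\sum_{n=1}^NC_\varepsilon^n$, with $C^n_\varepsilon\in\mathcal N$ to be chosen. With a formal parameter $\lambda$, define
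$$f^\star[\phi]=\xi_\varepsilon+\lambda F(\phi)+\sum_n\lambda^nC_\varepsilon^n(\phi),\qquad f[\phi]=\delta_0\otimes x+\mathbf 1_{t>0}f^\star[\phi].$$
At $\lambda=1$, equation (1.2) reads $u=G*f[u]$.

The *effective force* $V_j=V_j(\varepsilon,x)$ is the unique formal power series solving
$$V_j[\phi]=f\big[\phi+G_{>j}*V_j[\phi]\big].\tag{2.4}$$
The stationary force $V_j^\star$ is defined in the same way from $f^\star$. A superscript $n$ denotes the coefficient of $\lambda^n$, and a superscript $n,m$ denotes its $m$-linear part. Thus $V_j^0=f^0$. We set $V_j^{\le N}=\sum_{n\le N}V_j^n$.

Uniqueness in (2.4) gives
$$V_{j-1}[\phi]=V_j\big[\phi+G_j*V_{j-1}[\phi]\big].\tag{2.5}$$
Hence $\Delta_j^{n,m}:=V_{j-1}^{n,m}-V_j^{n,m}$ is a finite linear combination of terms
$$V_j^{n_0,m_0+b}\big[\phi,\dots,\phi,\ G_j*V_{j-1}^{n_1,m_1}[\phi],\dots,G_j*V_{j-1}^{n_b,m_b}[\phi]\big],\tag{2.6}$$
where $b,n_0\ge1$, $\sum n_l=n$ and $\sum m_l=m$. Every factor has an index earlier than $(n,m)$. Moreover,
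$$\rho(n_0,m_0+b)+\sum_{l=1}^b\big(\sigma+\rho(n_l,m_l)\big)=\rho(n,m),\tag{2.7}$$
and likewise for $\rho_0$.

**Lemma 2.3.** Fix $\varepsilon>0$ and a smooth $x$.

(a) The values of $V_j^n$ vanish for $t<0$ and agree with those of $V_j^{\star n}$ for $t>2N\ell_j^\sigma$.

(b) Let $n\ge1$. Suppose each spatial derivative of $\phi_j$ is bounded on bounded time intervals, uniformly in $j$. Then almost surely the same holds for $V_j^n[\phi_j]$, and $V_j^n[\phi_j]-f^n[\phi_j]\to0$ for $t\ne0$.

(c) Statement (b) also holds for $V^\star$, and $\|V_j^{\star n,m}-f^{\star n,m}\|_0^\star\to0$.

*Proof.* Claim (a) follows by induction on $n$, since $G_{>j}$ is supported in $0\le t\le2\ell_j^\sigma$.

Unfolding (2.4) writes $V_j^n-f^n$ as a finite sum of iterated convolutions, each containing at least one $G_{>j}$. Move all spatial derivatives onto $\phi$ and $G_{>j}*f^0$. By (2.1), the weighted $L^1$ norm of $G_{>j}$ is $O(\ell_j^\sigma)$. The spatial derivatives of $G_{>j}*\xi_\varepsilon$ and $G_{>j}*(\mathbf 1_{t>0}\xi_\varepsilon)$ are Gaussian fields of size $\ell_j^{\sigma/2-}$, with Malliavin derivatives of size $\ell_j^\sigma$ in $L^2_tL^{q_0}$. Those of $G_{>j}*(\delta_0\otimes x)$ are bounded and vanish for $t>2\ell_j^\sigma$. This gives (b) and (c). ∎

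## 3 Renormalisation at stationarity

**Proposition 3.1.** One can choose $C_\varepsilon^n\in\mathcal N$ so that, uniformly in $\varepsilon$,
$$\|V_j^{\star n,m}\|_j^\star\lesssim\ell_j^{\rho_0(n,m)-}.$$
As $\varepsilon\to0$, these families converge in the corresponding seminorms to limits independent of $\chi$.

*Proof.* For $n=0$, write $\xi=\sum_k\partial_j^k(\eta_{k,j}*\xi)$. By the Sobolev embedding, $D\xi$ is bounded from $\mathcal H$ to $L_t^2L^{q_0}$. The proof of Lemma 2.2(b) therefore gives, for small $\kappa$,
$$\|\xi_\varepsilon\|_j^\star\lesssim\ell_j^{-\sigma-\alpha_0-\kappa},\qquad\|\xi_\varepsilon-\xi\|_j^\star\lesssim\varepsilon^\kappa\ell_j^{-\sigma-\alpha_0-2\kappa}.\tag{3.1}$$

Let $n\ge1$ and assume the bound for all earlier indices. We drop the superscripts $n,m$. By (2.6), (2.7) and Lemma 2.1, $\|\Delta_j^\star\|_j^\star\lesssim\ell_j^{\rho_0-}$. Put $c_j^k=\mathrm{Loc}^k\Delta_j^\star$, so that $|c_j^k|\lesssim\ell_j^{\rho_0+k-}$. Symmetry under $\iota$ shows that $c_j^k=0$ unless $m+k$ is odd, and that $\mathbf E\Delta_j^\star=0$ if $m=0$.

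For fixed $\varepsilon$, the series $\sum_jc_j^k$ telescopes and converges by Lemma 2.3(c). It depends only on earlier counterterms. We define the part of type $(m,k)$ of $C_\varepsilon^n$ to be $-\sum_{j\ge1}c_j^k$ if $\rho_0+k\le0$, and zero otherwise. Then $C_\varepsilon^n\in\mathcal N$.

Lemma 2.3(c) now gives
$$V_i^\star=\sum_{j>i}(\Delta_j^\star-\mathbf E\Delta_j^\star)+\sum_{j>i}(\mathbf E\Delta_j^\star-\mathrm{Loc}\,\Delta_j^\star)+\Big(f^\star+\sum_{j>i}\mathrm{Loc}\,\Delta_j^\star\Big).$$
We bound the three terms at scale $i$.

- The first is $O(\ell_i^{\rho_0-})$ by Lemma 2.2(b), because $\rho_0+\sigma+\alpha_0\ge\gamma_0$.
- The second vanishes for $m=0$. For $m\ge1$ it is $O(\ell_i^{\rho_0-})$ by Lemma 2.2(c), because $\rho_0+\theta\ge\gamma_0-\sigma+\theta>0$.
- Consider the part of the third term with $k$ derivatives. If $\rho_0+k\le0$, it equals $-\sum_{j\le i}c_j^k$, plus the corresponding part of $F$ when $n=1$. Otherwise it equals $\sum_{j>i}c_j^k$, since every monomial of $F$ has $\rho_0(1,m)+k\le0$. In both cases its coefficients are $O(\ell_i^{\rho_0+k-})$, so its norm is $O(\ell_i^{\rho_0-})$.

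This closes the induction. Each step is multilinear in the earlier objects, up to the fixed term $F$. The same estimates therefore bound the difference between two regularisations by the difference of the noises, and convergence follows from (3.1). ∎

**Remark 3.2.** The last argument will be used again. We call a bound *stable* if it is obtained by composing finitely many multilinear estimates. Differences then obey the same bound with one input replaced by a difference, so the construction is Lipschitz on bounded sets. The exponent $\kappa$ needed for the inputs never depends on $p$.

**Remark 3.3.** Suppose $F=-u^3$ and $\alpha_0<1$. Sign change and reflection are then separate symmetries, so $m$ is odd and $k$ is even. Since $\Delta_j^{\star1,3}=0$, the condition $\rho_0+k\le0$ leaves only a mass counterterm.

## 4 State space

We prove Theorem 1.3 at the end of this section. We first treat random initial conditions, and then bounded perturbations.

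### 4.1 Random initial conditions

Set $B_j^{n,m}=V_j^{n,m}-\vartheta_jV_j^{\star n,m}$. By Lemma 2.3(a), its values are supported in $0\le t\le2N\ell_j^\sigma$.

**Proposition 4.1.** Let $Y$ be admissible and almost surely smooth. For $V_j=V_j(\varepsilon,Y)$,
$$\|V_j^{n,m}\|_j^\flat\lesssim\ell_j^{\rho_0(n,m)-},\qquad\|B_j^{n,0}\|_0^\flat\lesssim\ell_j^{\gamma_0-}\quad(n\ge1).$$
These bounds are uniform in $\varepsilon$, and stable with respect to $\xi_\varepsilon$ and to $Y$ in the seminorms $[\cdot]_{\kappa,p}$.

*Proof.* The proofs of (3.1) and Lemma 2.2(a) apply to $\mathbf 1_{t>0}\xi_\varepsilon$. For $\delta_0\otimes Y$ we use the coefficients $\eta_{k,j}(t,\cdot)*Y$. This convolution maps $B^{-\kappa}_{q,\infty}$ to $L^q$ with norm $O(\ell_j^{-\sigma-\kappa})$, and to $L^\infty$ with norm $O(\ell_j^{-\sigma-\alpha_0-\kappa})$. As $Y$ is centred, the argument of Lemma 2.2(b) settles the case $n=0$.

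Let $n\ge1$ and assume the first bound for earlier indices. The functional
$$\Gamma_j:=B_{j-1}-B_j=\Delta_j-\vartheta_{j-1}V_{j-1}^\star+\vartheta_jV_j^\star$$
is supported in $0\le t\lesssim\ell_j^\sigma$. By (2.6), (2.7), Proposition 3.1 and Lemma 2.2(a), it satisfies $\|\Gamma_j\|_j^\flat\lesssim\ell_j^{\rho_0-}$. If $m=0$, it is centred by symmetry.

Set $g=\sigma$ for $m\ge1$ and $g=\sigma+\alpha_0$ for $m=0$. In both cases $g+\rho_0\ge\gamma_0$. By Lemma 2.3, $B_j[\phi]\to0$ as distributions. Lemma 2.2(d) therefore gives, for $i\le j$,
$$\|B_j\|_i^\flat\le\sum_{j'>j}\|\Gamma_{j'}\|_i^\flat\lesssim\ell_i^{-g}\,\ell_j^{g+\rho_0-}.$$
The choices $i=j$ and $i=0$ yield the two bounds. ∎

### 4.2 The rough part of the solution

Define Picard iterates across scales by
$$\psi_j^0=0,\qquad\psi_j^k=\sum_{i=1}^jG_i*V_{i-1}^{\le N}[\psi_{i-1}^{k-1}],$$
and set
$$Z_j=\sum_{n=1}^NG_j*V_{j-1}^n[\psi_{j-1}^{N-1}],\qquad\psi=G_{>0}*f^0+\sum_{j\ge1}Z_j .$$
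For fixed $\varepsilon$ and smooth $x$, Lemma 2.3(b) shows that $\psi$ is locally bounded and smooth in space, and that $\psi=\lim_j\psi_j^N$ for $t>0$. We take $\psi$ right-continuous, so that $\psi(0)=x$. The same construction with $V^\star$ gives $Z_j^\star$ and $\psi_\varepsilon^\star$.

**Lemma 4.2.**

(a) In the setting of Proposition 4.1, one has the stable bound
$$\Big\|\sup_{|t|\le p}|Z_j(t)|_{\mathcal C^{-\alpha}}\Big\|_{L^p}\lesssim\ell_j^{\gamma_0/2}.$$

(b) The processes $\psi_\varepsilon^\star$ and $G_{>0}*(\mathbf 1_{t>0}\xi_\varepsilon)$ converge in probability in $C([0,T],\mathcal C^{-\alpha})$ for every $T$.

(c) Let $\psi^\star=\lim\psi_\varepsilon^\star$. With $\zeta$ replaced by $\zeta'$, the distributions $\psi_\varepsilon^\star(t)$ and $\psi^\star(t)$ are admissible, and
$$[\psi_\varepsilon^\star(t)-\psi^\star(t)]_{\kappa,p}\to0,\qquad[\psi^\star(t)-\psi^\star(t')]_{\kappa,p}\lesssim|t-t'|^c,$$
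where $c>0$ depends on $\kappa$ but not on $p$.

*Proof.* We first show by induction on $k$ that $|\psi_j^k|_j^\flat\lesssim\ell_j^{-\alpha_0-}$. Given this for $k-1$, Lemma 2.1 bounds the contribution of $V_{i-1}^n$ by $\ell_i^{n\gamma_0-\alpha_0-}$ in $|\cdot|_i^\flat$. We then sum over $i\le j$, using $|\phi|_j^\flat\le(\ell_i/\ell_j)^{\alpha_0}|\phi|_i^\flat$.

In particular $|Z_j|_j^\flat\lesssim\ell_j^{\gamma_0-\alpha_0-}$. The Malliavin part of this bound gives, locally uniformly in time,
$$[Z_j(t)]\lesssim\ell_j^{\gamma_0-},\qquad[Z_j(t)-Z_j(t')]\lesssim\ell_j^{\gamma_0-}\big(1\wedge\ell_j^{-\sigma}|t-t'|\big).\tag{4.1}$$
The same holds for $Z_j^\star$.

For the Gaussian terms, let $d/q_1=\alpha_0+\kappa$ with $\kappa$ small. Convolution with $G_j$ maps $L_t^2L^{q_0}$ to $L_t^\infty L^{q_1}$ with norm $O(\ell_j^\kappa)$, and $L^{q_1}\subset B_{q,\infty}^{-\kappa}$. Hence $G_j*\xi$ and $G_j*(\mathbf 1_{t>0}\xi)$ satisfy (4.1) in $[\cdot]_{\kappa,p}$, with $\ell_j^\kappa$ in place of $\ell_j^{\gamma_0-}$. Their mollifications converge because
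$$[\chi^\varepsilon*X-X]_{2\kappa,p}\lesssim\varepsilon^\kappa[X]_{\kappa,p}.\tag{4.2}$$
Summing over $j$ and using stability proves (c).

Finally, for centred $X$, applying (1.3) to Littlewood–Paley blocks gives
$$\big\||X|_{\mathcal C^{-\alpha}}\big\|_{L^p}\lesssim[X]_{\kappa,p}\tag{4.3}$$
when $\kappa$ is small and $p$ is large. All the fields above are centred. Kolmogorov's criterion now gives (a) and (b). ∎

### 4.3 Definition of the state space

For smooth deterministic $x$, define the *enhanced initial condition*
$$\mathbf X(\varepsilon,x)=\big(x,\ (V_j^{n,m}),\ (B_j^{n,0})_{n\ge1},\ (Z_j)\big).$$
Its entries, apart from $x$, are random variables depending on $\zeta$. Let $\mathscr E$ be the Fréchet space of such collections, with seminorms
$$\|\mathbf X\|_p=|x|_{\mathcal C^{-\alpha}}+\sum_{j,n,m}\ell_j^{-\rho(n,m)}\|V_j^{n,m}\|_{j,p}^\circ+\sum_{j,\,n\ge1}\|B_j^{n,0}\|_{0,p}^\circ+\sum_{j\ge1}\Big\|\sup_{t\le p}|Z_j(t)|_{\mathcal C^{-\alpha}}\Big\|_{L^p}.$$
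The noise is integrated out in these seminorms, so $\mathbf X(\varepsilon,x)$ is a deterministic point of $\mathscr E$. The terms $B_j^{n,0}$ play the role of the integrability condition at $t=0$ in [CCHS24].

**Lemma 4.3.** The map $(\mathbf X(\varepsilon,x),w)\mapsto\mathbf X(\varepsilon,x+w)$ is bounded and Lipschitz on bounded sets, for smooth $w$ measured in the supremum norm. This holds uniformly in $\varepsilon$, also when two values of $\varepsilon$ are compared.

*Proof.* All seminorms are of type $\circ$. Let $W_j^{n,m}=V_j^{n,m}(\varepsilon,x+w)-V_j^{n,m}(\varepsilon,x)$, which is supported in $0\le t\le2N\ell_j^\sigma$. We claim that, for $i\le j$,
$$\|W_j^{n,m}\|_i\lesssim(\ell_j/\ell_i)^\sigma\,\ell_j^{\rho(n,m)+\alpha}.\tag{4.4}$$
For $n=0$, this is the bound $\|\delta_0\otimes w\|_i\lesssim\ell_i^{-\sigma}|w|_\infty$. For $n\ge1$, the increment $W_{j-1}-W_j$ is a sum of terms (2.6) containing at least one earlier factor $W$. Its norm at scale $j$ is thus $O(\ell_j^{\rho+\alpha})$. Since $W_j\to0$ weakly and $\sigma+\rho+\alpha\ge\gamma$, summing the bounds of Lemma 2.2(d) proves (4.4). The cases $i=j$ and $i=0$ control the first two sums in $\|\cdot\|_p$.

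For the last sum, Lemma 2.1 gives $|\psi_j^k|_j\lesssim\ell_j^{-\alpha}$ for both initial conditions. The difference $e_j^k$ of the two iterates equals $(\vartheta_j-\vartheta_0)P_tw$ plus a sum over $1\le i\le j$ of terms of size
$$\ell_i^\gamma\big(|w|_\infty+|e_{i-1}^{k-1}|_{i-1}\big).$$
By induction on $k$, the quantity $|e_j^k|_j$ is bounded in $j$. Hence the difference of the two fields $Z_j$ is $O(\ell_j^\gamma)$ in the supremum norm. All these bounds are stable. ∎

Proposition 4.1 and Lemma 4.2 with $Y=0$ show that $\mathbf X(\varepsilon,0)$ converges in $\mathscr E$. By Lemma 4.3, the limit $\mathbf X(x)=\lim_{\varepsilon\to0}\mathbf X(\varepsilon,x)$ then exists for every smooth $x$. By stability, it does not depend on $\chi$. Let $\mathscr S$ be the closure in $\mathscr E$ of these limits.

**Lemma 4.4.** An element of $\mathscr S$ is determined by its first component.

*Proof.* By Lemma 2.1, the identities (2.6), the support property and the definitions of $B_j$ and $Z_j$ pass to $\mathscr S$. It therefore suffices to show that $x$ determines every $V_j^{n,m}$. This is clear for $V_j^0=\delta_0\otimes x+\mathbf 1_{t>0}\xi$.

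Suppose two elements agree at all indices earlier than $(n,m)$. By (2.6), the difference $W$ of their components $V_j^{n,m}$ does not depend on $j$. If $m\ge1$, Lemma 2.2(d) gives $\|W\|_0^\circ\lesssim\ell_j^{\sigma+\rho(n,m)}\le\ell_j^\gamma$ for every $j$, so $W=0$. If $m=0$, then $W$ is the difference of the components $B_j^{n,0}$. These are summable in $\|\cdot\|_0^\circ$, so again $W=0$. ∎

**Definition 4.5.** Let $\mathcal S$ be the set of first components of $\mathscr S$, with the topology of $\mathscr S$. Write $\mathbf X(x)$ for the element above $x\in\mathcal S$. For smooth $x_k$, we write $(\varepsilon_k,x_k)\rightsquigarrow x$ if $\varepsilon_k\to0$ and $\mathbf X(\varepsilon_k,x_k)\to\mathbf X(x)$.

Every $x\in\mathcal S$ admits such a sequence.

**Proposition 4.6.**

(a) If $(\varepsilon_k,x_k)\rightsquigarrow x$ and smooth functions $w_k$ converge uniformly to $w$, then $x+w\in\mathcal S$ and $(\varepsilon_k,x_k+w_k)\rightsquigarrow x+w$.

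(b) Every admissible $Y$ lies in $\mathcal S$ almost surely. If $Y_k$ are smooth and admissible, $[Y_k-Y]_{\kappa,p}\to0$ for all $\kappa,p$, and $\varepsilon_k\to0$, then $(\varepsilon_k,Y_k)\rightsquigarrow Y$ in probability.

(c) There is $\kappa>0$ such that, for every $p$ and some $p'$,
$$\big\|\,\|\mathbf X(Y)-\mathbf X(\bar Y)\|_p\big\|_{L^p}\lesssim[Y-\bar Y]_{\kappa,p'}$$
on bounded families of admissible distributions.

*Proof.* (a) By Lemma 4.3, $\mathbf X(\varepsilon_k,x_k+w_k)$ converges, and the limit does not depend on the sequences chosen. Choose instead smooth $x_k\to x$ in $\mathcal S$, and let $\varepsilon_k\to0$ sufficiently fast. This shows that the limit lies in $\mathscr S$. Its first component is $x+w$.

(b), (c) Freeze $\zeta'$ in the representations provided by Proposition 4.1. By Minkowski's inequality, the $L^p(\zeta')$ norm of the resulting seminorm is at most the seminorm computed jointly in $(\zeta,\zeta')$. Since $\rho<\rho_0$, Proposition 4.1, Lemma 4.2(a) and (4.3) show that $\mathbf X(\varepsilon_k,Y_k)$ is Cauchy in $L^p(\zeta')$ for every seminorm of $\mathscr E$. The limit is independent of the sequences and satisfies the Lipschitz bound in (c).

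By (4.2), we may take $Y_k=\chi^{1/k}*Y$ and send $\varepsilon\to0$ first. Thus the limit lies in $\mathscr S$ almost surely, and its first component is $Y$. ∎

*Proof of Theorem 1.3.* The space $\mathscr S$ is complete, and Lemma 4.4 injects it continuously into $\mathcal C^{-\alpha}$. Passing to the limit in Lemma 4.3 gives continuity of addition. In particular, $C(\mathbf T^d)\to\mathcal S$ is continuous with dense image, so $\mathcal S$ is separable. Part 2 is Proposition 4.6(b). The free field is admissible because $H^{\beta+\sigma/2}\subset L^q$. ∎

## 5 Solution theory

The main result of this section is a deterministic stability estimate. Fix a realisation of the noise and $M\ge1$. The *pathwise norm* of a functional is defined like $\|\cdot\|_{j,p}^\circ$, without the expectation, on a time window which is sufficiently large in terms of $M$.

**Proposition 5.1.** Let $u=\Phi^\varepsilon(x)$ and $\bar u=\Phi^{\bar\varepsilon}(\bar x)$ exist on $[0,T]$, where $T\le M$, with $\mathcal C^{-\alpha}$ norms at most $M$. Suppose the functionals $V_j^{n,m}$ and $V_j^{\star n,m}$ of both equations have pathwise norms at most $M\ell_j^{\rho(n,m)}$. Suppose also that the differences between the two equations have pathwise norms at most $\eta\,\ell_j^{\rho(n,m)}$, where $\eta\le1$.

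Set $v=u-\psi$, $w=u-\psi_\varepsilon^\star$ and $c=\gamma/(\alpha+\gamma)$. Then, for $t_0>0$,
$$\sup_{[0,T]}|v|_\infty\le C,\qquad\sup_{[0,T]}|v-\bar v|_\infty\le C\eta^c,\qquad\sup_{[t_0,T]}|w-\bar w|_\infty\le C_{t_0}\eta^c .$$
The constants depend on $M$, but not on $\varepsilon,\bar\varepsilon,x,\bar x$.

We use the following form of Gronwall's lemma.

**Lemma 5.2.** Let $e\ge0$ be finite and non-decreasing on $(-\infty,T]$, with $T\le M$, and zero for $t\le0$. If
$$e(t)\le A+C\sum_{j\ge0}\ell_j^\gamma\,e(t-\ell_j^\sigma)\qquad(t\le T),$$
then $e(T)\le C'A$, where $C'$ depends only on $C$ and $M$.

*Proof.* Choose $J$ with $C\sum_{j>J}\ell_j^\gamma\le1/2$. Then $e(t)\le2A+C''e(t-\ell_J^\sigma)$, and we iterate finitely many times. ∎

*Proof of Proposition 5.1.* We set $\lambda=1$ and abbreviate $V_j^{\le N}$ to $V_j$. Let $r$ be the largest order in use, and write $|\phi|_{j;t}=\max_{|k|\le r}\sup_{(-\infty,t)}|\partial_j^k\phi|$. For a distribution $R$, let $\|R\|_{j;t}$ be the infimum of $\sum_{|k|\le r}\sup|b_k|$ over decompositions $R=\sum\partial_j^kb_k$ on $(-\infty,t)$. The first quantity decreases with $j$ and the second increases.

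Multiplying by a cutoff, we may assume that the coefficients of $V_j$ vanish for $t<-1$. We have
$$|G_j*R|_{j;t}\lesssim\ell_j^\sigma\|R\|_{j-1;\,t-\ell_j^\sigma},\qquad|G_{\le0}*R|_{0;t}\lesssim\|R\|_{0;\,t-1},\tag{5.1}$$
for $R$ supported in $t\ge0$. All shifts in (2.2) point to the past. Hence, whenever $|\phi|_{j;t}+|\phi'|_{j;t}\lesssim\ell_j^{-\alpha}$,
$$\|V_j[\phi]\|_{j;t}\lesssim\ell_j^{-\sigma-\alpha},\qquad\|V_j[\phi]-V_j[\phi']\|_{j;t}\lesssim\ell_j^{\gamma-\sigma}|\phi-\phi'|_{j;t}.\tag{5.2}$$

*Step 1: the remainder.* Extend $u$ by zero to negative times, and set
$$u_j=G_{\le j}*f[u]=(\vartheta_j'G)*u,\qquad R_j=f[u]-V_j[u_j].$$
The smoothing estimates for $P_t$ give $|u_j|_{j;T}\lesssim\ell_j^{-\alpha}$. By definition,
$$u_0=G_{\le0}*(V_0[u_0]+R_0),\qquad u_j-u_{j-1}=G_j*(V_{j-1}[u_{j-1}]+R_{j-1}).\tag{5.3}$$
Let $\tilde u_j=u_{j-1}+G_j*V_{j-1}[u_{j-1}]$, which is also $O(\ell_j^{-\alpha})$. Then
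$$R_{j-1}-R_j=\big(V_j[u_j]-V_j[\tilde u_j]\big)+\big(V_j[\tilde u_j]-V_{j-1}[u_{j-1}]\big).\tag{5.4}$$
By (2.5), the second bracket consists of terms (2.6) of total order $n>N$. These have size $\ell_j^{n\gamma-\sigma-\alpha}\le\ell_j^\gamma$. Since $u_j-\tilde u_j=G_j*R_{j-1}$, the first bracket is bounded by a multiple of $\ell_j^\gamma\|R_{j-1}\|_{j-1;\,t-\ell_j^\sigma}$.

By Lemma 2.3(b), the $R_j$ are uniformly bounded functions which tend to zero for $t\ne0$. Thus $a(t)=\sup_j\|R_j\|_{j;t}$ is finite, and $R_i$ is the sum of (5.4) over $j>i$. It follows that
$$a(t)\lesssim1+\sum_j\ell_j^\gamma\,a(t-\ell_j^\sigma).$$
Lemma 5.2 gives $a(T)\lesssim1$.

*Step 2: differences.* Set
$$b(t)=\sup_j\|R_j-\bar R_j\|_{j;t},\qquad e(t)=\sup_j\ell_j^\alpha|u_j-\bar u_j|_{j;t}.$$
The first bracket in (5.4) equals $\int_0^1V_j'[\tilde u_j+s(u_j-\tilde u_j)]\,ds$ applied to $G_j*R_{j-1}$, where $V_j'$ is the derivative of $V_j$. Subtracting the two versions of (5.4) and using Step 1, we get
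$$b(t)\lesssim\eta+e(t)+\sum_j\ell_j^\gamma\,b(t-\ell_j^\sigma).$$
Lemma 5.2 gives $b(t)\lesssim\eta+e(t)$. Summing (5.3) over scales then yields
$$e(t)\lesssim\eta+\sum_j\ell_j^\gamma\,(e+b)(t-\ell_j^\sigma).$$
A last application of Lemma 5.2 shows that $e(T)\lesssim\eta$.

*Step 3: comparison with $\psi$.* By (5.1) and (5.2), $|\psi_j^k|_{j;T}\lesssim\ell_j^{-\alpha}$, and likewise $|\psi_j^k-\bar\psi_j^k|_{j;T}\lesssim\eta\ell_j^{-\alpha}$. By (5.3) and Step 1, the $j$-th increment of the sequence $u_j-\psi_j^{k+1}$ is bounded in $|\cdot|_{j;T}$ by a multiple of
$$\ell_j^\gamma\,|u_{j-1}-\psi_{j-1}^k|_{j-1;T}+\ell_j^\sigma .$$
Since $\alpha/\gamma\notin\mathbf N$, induction gives $|u_j-\psi_j^k|_{j;T}\lesssim\ell_j^{-(\alpha-k\gamma)_+}$.

As $(N-1)\gamma>\alpha$, the increments of $u_j-\psi_j^N$ are $O(\ell_j^\gamma)$. This sequence converges to $v$, which proves the first bound. Combining with Step 2,
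$$|v-\bar v|_\infty\lesssim\sum_j\min(\ell_j^\gamma,\eta\ell_j^{-\alpha})\lesssim\eta^c .\tag{5.5}$$

*Step 4: comparison with $\psi^\star_\varepsilon$.* We claim that, for each $k\le N$ and each $t_0>0$, the increments of $\psi_j^k-\psi_j^{\star k}$ are $O(\ell_j^\gamma)$ on $[t_0,T]$. Assume this for $k-1$. For all but boundedly many $j$, the increment on $[t_0,T]$ involves only times in $[t_0/2,T]$, at which $V_{j-1}=V_{j-1}^\star$. The claim then follows from (5.2) and the induction hypothesis on $[t_0/2,T]$. The remaining $j$ only affect the constant.

The argument for (5.5) now applies to $\psi-\psi_\varepsilon^\star$, and hence to $w=v+(\psi-\psi_\varepsilon^\star)$. ∎

### 5.1 Proof of Theorem 1.4

For fixed $\varepsilon$ and smooth $x$, the pathwise norms are almost surely finite and $\psi$ is locally bounded. By Proposition 5.1, a solution which stays bounded in $\mathcal C^{-\alpha}$ stays bounded in $L^\infty$. Hence $\Phi^\varepsilon(x)\in\mathcal W$.

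Let $(\varepsilon_k,x_k)\rightsquigarrow x$ and $u^k=\Phi^{\varepsilon_k}(x_k)$. Choose nearly optimal representations. By the definition of $\mathscr E$, Proposition 3.1 and Minkowski's inequality, the pathwise constants required in Proposition 5.1 are bounded in probability. The constant $\eta$ for the pair $(u^k,u^{k'})$ tends to zero in probability as $k,k'\to\infty$. By the definition of $\mathscr E$ and Lemma 4.2(b), the rough parts $\psi$ are Cauchy in probability in $C([0,M],\mathcal C^{-\alpha})$.

Apply Proposition 5.1 up to the minimum of $M$ and the first time at which $u^k$ or $u^{k'}$ has norm at least $M+1$. Up to that time, their distance tends to zero in probability. If the exit occurs and their distance is less than $1$, both cutoffs $\omega_M$ vanish from then on. So $(u^k)$ is Cauchy in probability in $\mathcal W$.

Interlacing two sequences shows that the limit $\Phi(x)$ depends only on $x$, and not on $\chi$. It is adapted and starts at $x$. A diagonal argument gives continuity in $x$. For smooth $x$, we may take $x_k=x$. ∎

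## 6 The Markov process

We now prove Theorem 1.5. Since $\Phi$ is continuous in probability and $\mathcal S$ is separable, we may choose a version which is jointly measurable in $x$ and $\zeta|_{t>0}$. By the Lusin–Souslin theorem, the Borel sets of $\mathcal S$ are those inherited from $\mathcal C^{-\alpha}$.

Take $(\varepsilon_k,x_k)\rightsquigarrow x$ and write
$$u^k=\Phi^{\varepsilon_k}(x_k)=\psi_{\varepsilon_k}^\star+w^k,\qquad u=\psi^\star+w .$$
By Proposition 5.1 and Lemma 4.2(b), we may pass to a subsequence along which, almost surely, $u^k\to u$ in $\mathcal W$ and $w^k\to w$ locally uniformly on $(0,T^*)\times\mathbf T^d$. In particular, $w$ is continuous there.

*Continuity in $\mathcal S$.* The map $\mathbf X$ is deterministic, so the conclusions of Proposition 4.6(b),(c) concern only the laws of the random data. They therefore apply to $\psi^\star(t)$. By Lemma 4.2(c) and Kolmogorov's criterion, $\psi^\star$ has a modification which is continuous in $\mathcal S$. This modification is also continuous in $\mathcal C^{-\alpha}$, so it is indistinguishable from $\psi^\star$. By Theorem 1.3, $u=\psi^\star+w$ is continuous in $\mathcal S$ on $(0,T^*)$.

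*The flow property.* Fix $s>0$. By Lemma 4.2(c) and Proposition 4.6(b), along a further subsequence we have $(\varepsilon_k,\psi_{\varepsilon_k}^\star(s))\rightsquigarrow\psi^\star(s)$ almost surely. Proposition 4.6(a) then gives
$$(\varepsilon_k,u^k(s))\rightsquigarrow u(s)\qquad\text{a.s. on }\{s<T^*\}.\tag{6.1}$$
Define $g_k(a,b)=\mathbf E\,d_{\mathcal W}(\Phi^{\varepsilon_k}(a),\Phi(b))$. By (6.1) and Section 5.1, $g_k(u^k(s),u(s))\to0$ almost surely on $\{s<T^*\}$.

Let $A_k$ be the event that both $u$ and $u^k$ exist beyond time $s$. The counterterms do not depend on time, so on $A_k$ we have
$$u^k(s+\cdot)=\Phi^{\varepsilon_k}\big(u^k(s);\zeta(s+\cdot)\big).$$
The event $A_k$ and the values $u^k(s),u(s)$ are $\mathcal F_s$-measurable, and the noise after time $s$ is independent of $\mathcal F_s$. Therefore
$$\mathbf E\Big[\mathbf 1_{A_k}\,d_{\mathcal W}\big(u^k(s+\cdot),\Phi(u(s);\zeta(s+\cdot))\big)\Big]=\mathbf E\big[\mathbf 1_{A_k}\,g_k(u^k(s),u(s))\big]\to0 .$$
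On $\{s<T^*\}$, the event $A_k$ eventually holds and $u^k(s+\cdot)\to u(s+\cdot)$. This proves (1.4), and with it the simple Markov property.

*Stopping times.* Let $H$ be bounded and continuous on $\mathcal W$. By Theorem 1.4, $h(a)=\mathbf EH(\Phi(a))$ is continuous on $\mathcal S$. Let $\tau$ be a stopping time, and let $\tau_k\downarrow\tau$ be its dyadic approximations. For $A\in\mathcal F_\tau$ with $A\subset\{\tau>0\}$, identity (1.4) gives
$$\mathbf E\big[\mathbf 1_{A\cap\{\tau_k<T^*\}}H(u(\tau_k+\cdot))\big]=\mathbf E\big[\mathbf 1_{A\cap\{\tau_k<T^*\}}h(u(\tau_k))\big].$$
On $\{0<\tau<T^*\}$, we have $u(\tau_k)\to u(\tau)$ in $\mathcal S$ and $u(\tau_k+\cdot)\to u(\tau+\cdot)$ in $\mathcal W$. We may thus replace $\tau_k$ by $\tau$. The event $\{\tau=0\}$ belongs to the trivial $\sigma$-field $\mathcal F_0$ and needs no argument. This is the strong Markov property. ∎
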